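# A Rips construction with kernels of type $F_n$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that, for every $n$, a group is the quotient of a word hyperbolic group by a normal subgroup of type $F_n$ if and only if it is of type $F_{n+1}$. For $n\ge2$ the hyperbolic group can be chosen to be the fundamental group of a compact special cube complex of dimension $n+1$. The proof rests on a hyperbolization procedure which works in all dimensions and keeps prescribed parts of the vertex links highly connected. It makes no use of arithmetic lattices.

## 1. Introduction.

Rips [R] proved that every finitely presented group $Q$ fits into an exact sequence
$$1\to N\to G\to Q\to1\tag{1.1}$$
with $G$ word hyperbolic and $N$ finitely generated. There are many refinements, in which for example $G$ is virtually special [HW], $N$ is a quotient of a prescribed hyperbolic group [BO], or $G$ is cubulated and has large cohomological dimension [Ar]. They use small cancellation, and they guarantee only finite generation of $N$. In the original construction $N$ is not finitely presented unless $Q$ is finite [Bi]. In this paper we determine, for every $n$, which groups $Q$ occur when $N$ is required to be of type $F_n$.

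Normal subgroups of hyperbolic groups with higher finiteness properties have been hard to find. For $Q=\mathbb Z$, kernels of type $F_n$ but not $F_{n+1}$ were constructed by Brady [Br] for $n=2$, and in [LMP] for $n=3$. Llosa Isenrich and Py [LP] obtained them for all $n$, using complex hyperbolic arithmetic lattices. There are also a non-hyperbolic kernel of type $F$ [IMM], finitely presented kernels of maps onto $\mathbb Z^k$ [KL], and finitely presented kernels in cubulated groups of every dimension $\ge3$ [IMN]. In all published examples known to us in which $N$ is finitely presented, the quotient is hyperbolic or virtually abelian.

Recall that a group is *of type $F_n$* if it has a classifying space with finite $n$-skeleton. Type $FP_n$ is the weaker homological version of this property. Our main result is the following.

**1.1 Theorem (Main Theorem).** *Let $n\ge2$, and let $Q$ be a group of type $F_{n+1}$. Then there is an exact sequence (1.1) in which $N$ is of type $F_n$, and $G$ is word hyperbolic and is the fundamental group of a compact special cube complex of dimension $n+1$. If $Q$ is infinite, then $N$ is not of type $FP_{n+1}$.*

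**1.2 Corollary.** *For every $n\ge2$, each of the following occurs for some normal subgroup $N$ of type $F_n$ in a compact special hyperbolic group $G$ of dimension $n+1$:*

1. *$G/N\cong\mathbb Z$, and $N$ is not of type $FP_{n+1}$;*
2. *the membership problem for $N$ in $G$ and the conjugacy problem in $N$ are unsolvable;*
3. *$N$ has infinite index in $G$, and the inclusion induces an isomorphism of profinite completions;*
4. *$\mathrm{Out}(N)$ contains a prescribed group of type $F_{n+1}$.*

**Remarks.**

(1) The assumption on $Q$ is necessary. Hyperbolic groups are of type $F_\infty$, and the quotient of a group of type $F_{n+1}$ by a normal subgroup of type $F_n$ is of type $F_{n+1}$ (Section 7.2 in [Geo]). Together with [R] for $n=1$, this gives the characterization stated in the abstract.

(2) The dimension $n+1$ cannot be lowered, since a group of type $F_n$ and of cohomological dimension $\le n$ is of type $FP_\infty$.

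(3) Part 1 of the corollary gives cubulated counterparts of the examples of [LP], in the least possible dimension. The classical results corresponding to parts 2 and 3, in [BBMS] and [BG], concern finitely presented subgroups of *products* of hyperbolic groups. According to the preprint [OAI], some group of type $F_\infty$ contains all finitely presented groups. Granting this, so does $\mathrm{Out}(N)$ for a suitable $N$ as in part 4.

The filtration in our proof resembles the one in Świątkowski's description of boundaries of Coxeter groups [Sw]. He exhausts a Coxeter–Davis complex one vertex at a time, and each step is a local modification determined by a part of the link of the new vertex. Only the topology of these parts matters, so their combinatorics can be chosen to make the group hyperbolic. We work with convex subcomplexes of Coxeter–Davis complexes, where the link may vary from vertex to vertex. We order the vertices by their images in a complex with fundamental group $Q$, and we keep track of homotopy groups rather than of an inverse limit. In this form the filtration argument is an instance of the Morse theory of Bestvina and Brady [BB]. Most of the work goes into constructing a complex to which it applies.

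Sections 2 and 3 introduce folded complexes and an extension property for maps between them, called ampleness. In Section 4 we show that every folded complex is resolved, in an ample way, by a special one. In Section 5 we state Hyperbolization Lemma and deduce Theorem 1.1 and Corollary 1.2 from it. The lemma is proved in Section 6.

## 2. Folded complexes and their labellings.

In this section we fix the language used in the rest of the paper. Put $I=[0,1]$.

**2.1 Definition.** A *$d$-folded complex* is a finite cube complex $Z$, possibly disconnected, with simplicial vertex links, together with a cubical map $Z\to I^d$ which sends each closed cube isomorphically onto a face. Thus each vertex has a *position* in $\{0,1\}^d$, and each edge has a *direction* in $\{1,\dots,d\}$. A *morphism* is a cubical map commuting with the maps to $I^d$.

We identify the vertices of the link $\mathrm{Lk}(z)=\mathrm{Lk}(z,Z)$ with the edges at $z$. Two such edges are *adjacent* if they span a square. The fibre product of two morphisms with a common target is again a folded complex, whose cubes are the pairs of cubes with the same image.

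A folded complex is *NPC* (nonpositively curved) if its links are flag. A *flag piece* of an arbitrary folded complex $Z$ is a subcomplex $Z'$ such that, for each vertex $z$ of $Z'$, the link $\mathrm{Lk}(z,Z')$ is flag and is a full subcomplex of $\mathrm{Lk}(z,Z)$. Every closed cube is a flag piece. The preimage of a flag piece under a morphism with NPC source is a flag piece.

**2.2 Definition.** A *label graph* is a finite simplicial graph $\Lambda$ whose vertices, called *labels*, carry directions, with adjacent labels having distinct directions. We write $e\sim e'$ for adjacency. Homomorphisms of label graphs preserve directions and adjacency. An *embedding* is an isomorphism onto an induced subgraph.

A *$\Lambda$-labelled complex* is an NPC folded complex in which each edge has a label of the same direction, so that

- (l1) opposite sides of a square have equal labels;
- (l2) distinct edges at a vertex have distinct labels, and they are adjacent if and only if their labels are.

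Let $W(\Lambda)$ be the right-angled Coxeter group generated by the labels, in which adjacent labels commute. Let $T(\Lambda)$ be the folded complex with one cube for each pair consisting of a face of $I^d$ and a clique of $\Lambda$ with the same set of directions. Each of its components is covered by the Coxeter–Davis complex of $W(\Lambda)$, see [D]. A $\Lambda$-labelling of $Y$ is the same as a morphism $Y\to T(\Lambda)$ which is a local isometry. The folding makes hyperplanes embedded and two-sided, and (l1), (l2) exclude self-osculation and inter-osculation. So labelled complexes are special in the sense of [HW].

An edge path in a labelled complex is determined by its initial vertex and its word of labels. We call the path *reduced* if this word is reduced in $W(\Lambda)$. This means that between any two occurrences of a letter $e$ there is a letter neither equal nor adjacent to $e$. For a set $S$ of labels, $S^\perp$ is the set of labels adjacent to all elements of $S$. For a path $\alpha$, we write $\alpha^\perp$ for $S^\perp$, where $S$ is the set of labels of $\alpha$.

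**2.3 Fact.** *Let $Y$ be a $\Lambda$-labelled complex.*

1. *For each path there is a reduced path with the same endpoints, representing the same element of $W(\Lambda)$, and using no new labels.*
2. *If paths $\alpha,\beta$ start at the same vertex and $\beta$ has labels in $\alpha^\perp$, then the word of each of them can be read from every vertex of the other.*
3. *Let $y\cdot e$ be the other endpoint of the edge at $y$ labelled $e$, and let $y\cdot e=y$ if there is no such edge. This defines a right action of $W(\Lambda)$ on the vertex set of $Y$.*
4. *Suppose that for some $s$ there is no pair of reduced paths of length $s$ as in part 2. Then the components of $Y$ have hyperbolic fundamental groups.*

**Proof:** A word is reduced by transposing commuting letters and deleting subwords $ee$. By (l1) and (l2), these moves can be performed on paths, which gives part 1. Part 2 follows by completing squares one at a time.

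If $e\sim e'$, then $e'$ occurs at one end of an edge labelled $e$ exactly when it occurs at the other end. Together with (l2), this shows that $e$ and $e'$ act as commuting involutions, proving part 3.

A CAT(0) cube complex is hyperbolic if, for some $s$, its 1-skeleton contains no isometrically embedded $s\times s$ grid (Section 3 in [Gen]). Two sides of such a grid in the universal cover would project to paths excluded in part 4. ∎

## 3. Conical complexes and ample morphisms.

We describe an extension property which implies high connectivity of links and is preserved by fibre products. It is an ordered, and therefore weaker, version of the ampleness studied in [EFM], where connectivity is also deduced from a nerve theorem.

Let $K$ be a finite simplicial complex whose vertices carry directions from a finite set $J$ of integers, distinct on each simplex.

**3.1 Definition.** An *$m$-configuration for $i\in J$* is a set $S$ of at most $m$ vertices of $K$, none of direction $i$, such that those of direction $>i$ form a simplex $\tau$ (possibly empty), and all the others lie in the link of $\tau$.

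The complex $K$ is *$m$-conical* if, for every $i\in J$ and every such $S$, there is a vertex $v$ of direction $i$ such that $\rho\cup\{v\}$ is a simplex for every simplex $\rho\subset S$.

A complex is called *$k$-spherical* if it is $k$-dimensional and $(k-1)$-connected.

**3.2 Lemma.** *If $|J|=r\ge1$ and $K$ is $r^2$-conical, then $K$ is $(r-1)$-spherical.*

**Proof:** Choosing vertices one at a time, we find a simplex with $r$ vertices. This gives the dimension, and settles the case $r=1$.

Let $r\ge2$, and let $i_0=\min J$. A simplex with no vertex of direction $i_0$ is a configuration for $i_0$. Hence the stars of the vertices of direction $i_0$ cover $K$.

For distinct such vertices $v_1,\dots,v_j$, with $2\le j\le r$, the intersection of the stars is $K'=\bigcap_k\mathrm{Lk}(v_k,K)$. If $S$ is a configuration in $K'$, then $S\cup\{v_1,\dots,v_j\}$ is a configuration in $K$. It follows that $K'$ is $(r^2-r)$-conical with respect to $J\setminus\{i_0\}$. By induction it is $(r-3)$-connected, and in particular nonempty. Thus any $r$ of the stars meet, and the nerve of the cover is $(r-2)$-connected.

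The nerve theorem (Theorem 10.6 in [Bj]) says that if all nonempty $j$-fold intersections are $(k-j+1)$-connected, then the complex is $k$-connected if and only if the nerve is. We apply it with $k=r-2$. ∎

**3.3 Definition.** A morphism $\pi:Y\to Z$ of NPC folded complexes is *$m$-ample* if the following holds. Let $y$ be a vertex of $Y$, let $S\subset\mathrm{Lk}(y)$ be an $m$-configuration for $i$, and let $x$ be an edge of direction $i$ at $\pi(y)$ which is adjacent to all of $\pi(S)$. Then some edge at $y$ lying over $x$ is adjacent to all of $S$.

**3.4 Fact.**

1. *Coverings are $m$-ample, and so are compositions of $m$-ample morphisms.*
2. *If $Y\to Z$ is $m$-ample and $Z'\to Z$ is a morphism with $Z'$ NPC, then $Y\times_ZZ'$ is NPC and its projection to $Z'$ is $m$-ample. In particular, ampleness passes to restrictions over flag pieces.*
3. *If $\pi:Y\to Z$ is $m$-ample and $\Sigma$ is a label graph with at most $m$ vertices, then every homomorphism from $\Sigma$ to the 1-skeleton of $\mathrm{Lk}(\pi(y))$ lifts to $\mathrm{Lk}(y)$.*

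**Proof:** Morphisms send configurations to configurations. Since the links of $Z$ are simplicial, a set of edges at a vertex of $Y\times_ZZ'$ spans a cube if and only if both its projections do. These two remarks give parts 1 and 2. For part 3, lift the vertices in order of increasing direction. At each step, the lifts of the earlier neighbours form a configuration with $\tau=\emptyset$. ∎

*Generic inflations.*

A homomorphism $\Lambda^+\to\Lambda$ of label graphs is *$k$-generic* if it has the following property. Let $x\in\Lambda$, and let $A,A'\subset\Lambda^+$ be disjoint sets with $|A|+|A'|\le k$, such that the image of $A$ lies in $\{x\}^\perp$. Then some label over $x$, not in $A\cup A'$, is adjacent to all of $A$ and to none of $A'$.

Such homomorphisms exist. Take $D$ labels over each $x$, and join labels over adjacent labels independently with probability $1/2$. There are polynomially many requirements, and each fails with probability exponentially small in $D$. Adding one vertex at a time, we obtain the following consequence of $k$-genericity.

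> $(*)$ If $\Sigma\to\Lambda$ is a homomorphism and $|\Sigma|\le k$, then every embedding over $\Lambda$ of an induced subgraph of $\Sigma$ (possibly empty) into $\Lambda^+$ extends to an embedding of $\Sigma$ over $\Lambda$.

If $Y$ is $\Lambda$-labelled, we call $Y^+=Y\times_{T(\Lambda)}T(\Lambda^+)$ a *$k$-generic inflation* of $Y$. It is $\Lambda^+$-labelled, it has the same vertices as $Y$, and the projection $Y^+\to Y$ is $k$-ample.

## 4. Labelled resolutions of folded complexes.

The aim of this section is to replace an arbitrary folded complex, subject to no curvature condition, by a labelled one.

**4.1 Proposition.** *For every $d$-folded complex $Z$ and every $m\ge1$ there are a labelled $d$-folded complex $Y$ and a morphism $\pi:Y\to Z$ such that*

- (r1) *for every flag piece $Z'\subset Z$, the restriction $\pi^{-1}(Z')\to Z'$ is $m$-ample;*
- (r2) *$\pi$ has a section over the graph formed by all vertices of $Z$ and all edges of direction $d$.*

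**Proof:** We use induction on $d$. For $d=0$ take $Y=Z$.

Let $d\ge1$. Cutting along the last direction, write $Z=Z_0\cup(H\times I)\cup Z_1$. Here $Z_0,Z_1,H$ are $(d-1)$-folded, and $H\times\{\varepsilon\}$ is attached by a morphism $H\to Z_\varepsilon$. A flag piece $Z'$ decomposes in the same way into flag pieces $Z'_\varepsilon\subset Z_\varepsilon$ and $H'\subset H$. We will build $Y$ as a graph of spaces, in four steps.

**Step 1.** *The edge space.*

Apply the inductive hypothesis to get $Y_\varepsilon\to Z_\varepsilon$, with label graphs $\Lambda_\varepsilon$. Apply it once more, to the complex
$$\bar H=Y_0\times_{Z_0}H\times_{Z_1}Y_1,$$
to get $E^-\to\bar H$.

Replace the label of each edge of $E^-$ by a triple, consisting of this label and of the labels of the images of the edge in $Y_0$ and $Y_1$. Declare triples adjacent if they are adjacent in each coordinate. This is again a labelling. Let $E$ be an $m$-generic inflation of $E^-$, with label graph $\Lambda_E$. The morphisms $E\to Y_\varepsilon$ then act on labels through homomorphisms $\Lambda_E\to\Lambda_\varepsilon$.

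Let $Z'$ be a flag piece of $Z$, and let $\bar H'$ and $E'$ be the preimages of $H'$ in $\bar H$ and $E$. Two applications of Fact 3.4(2) show that $\bar H'$ is NPC and that $\bar H'\to H'$ is $m$-ample. The links of $\bar H'$ are full in those of $\bar H$, being preimages of full subcomplexes. So $\bar H'$ is a flag piece. By (r1) for $E^-$ and Fact 3.4,
$$E'\to H'\ \text{ is $m$-ample.}\tag{4.1}$$

**Step 2.** *The graph of spaces.*

Let $Y_\varepsilon^+$ be a $k$-generic inflation of $Y_\varepsilon$, with label graph $\Lambda_\varepsilon^+$, where $k=\max(m,|\Lambda_E|)$. Let $\mathcal F$ be the set of all pairs $f=(j_0,j_1)$ of embeddings $j_\varepsilon:\Lambda_E\to\Lambda^+_\varepsilon$ over $\Lambda_\varepsilon$. It is nonempty by $(*)$.

Each $j_\varepsilon$ determines a lift $E\to Y_\varepsilon^+$ of the morphism $E\to Y_\varepsilon$. This lift acts on labels through an embedding, so it maps links isomorphically onto full subcomplexes. Using these lifts as attaching maps, put
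$$Y^\flat=Y_0^+\cup(E\times I\times\mathcal F)\cup Y_1^+.$$
This is a $d$-folded complex with a natural morphism $\pi:Y^\flat\to Z$. It is NPC, because its links are obtained from flag complexes by coning off full subcomplexes.

To verify (r2), choose a vertex $y(z)$ over each vertex $z$ of $Z$. For each vertex $h$ of $H$, with images $z_0,z_1$, choose a vertex $\omega_h$ of $E$ over $(y(z_0),h,y(z_1))$. Fix a single $f\in\mathcal F$. The edges $\omega_h\times I\times\{f\}$ give the required section.

**Step 3.** *Verification of* (r1) *for $Y^\flat$.*

Let $y,S,i,x$ be as in Definition 3.3, for the restriction of $\pi$ over $Z'$. By symmetry assume that $y\in Y_0^+$.

Suppose that $i<d$ and $S$ contains no edge of direction $d$. Then we use ampleness of $Y_0^+\to Y_0\to Z_0$ over $Z_0'$.

Suppose that $i<d$ and $S$ contains an edge $\omega\times I\times\{f\}$. By the definition of a configuration, all other elements of $S$ are adjacent to this edge. So they come from a configuration in $\mathrm{Lk}(\omega,E')$. Since $Z'$ has flag links, $x$ comes from an edge of $H'$ adjacent to the image of this configuration. Now (4.1) provides the required edge.

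Finally, suppose that $i=d$. Then $x=h\times I$ for a vertex $h$ of $H'$. Let $z_1$ be the endpoint of $x$ in $Z_1$, and let $\Sigma$ be the graph spanned by $S$ in $\mathrm{Lk}(y,Y_0^+)$. We have a homomorphism $\Sigma\to\mathrm{Lk}(y,Y_0)$. Since $Z'$ has flag links, we also have homomorphisms
$$\Sigma\to\mathrm{Lk}(h,H')\to\mathrm{Lk}(z_1,Z_1').$$
Choose a vertex $y_1$ of $Y_1$ over $z_1$, and lift the last composition to $\mathrm{Lk}(y_1,Y_1)$ by Fact 3.4(3). Together, these maps send $\Sigma$ to the link of $(y,h,y_1)$ in $\bar H'$.

Choose a vertex $\omega$ of $E^-$ over $(y,h,y_1)$, and lift again, to $\mathrm{Lk}(\omega,E^-)$. By $(*)$, this map lifts further to an *embedding* $e\mapsto\tilde e$ of $\Sigma$ into the 1-skeleton of $\mathrm{Lk}(\omega,E)$. Sending the label of $\tilde e$ to the label of $e$, we embed an induced subgraph of $\Lambda_E$ into $\Lambda_0^+$, over $\Lambda_0$. Extend this to an embedding $j_0$ by $(*)$, and choose any $j_1$.

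For $f=(j_0,j_1)$, the attaching map sends $\omega$ to $y$ and each $\tilde e$ to $e$. So the edge $\omega\times I\times\{f\}$ lies over $x$ and is adjacent to all of $S$.

**Step 4.** *A labelled finite cover.*

Property (r1) passes to covers. It therefore suffices to find a labelled finite cover of $Y^\flat$ to which the section from Step 2 lifts. We take two covers in succession.

Hrushovski's theorem [Hr] says that every finite graph is an induced subgraph of a finite graph in which all isomorphisms between its induced subgraphs extend to automorphisms. Apply it to $\Lambda_0^+\sqcup\Lambda_1^+$. Then replace the vertices by pairs (vertex, direction $<d$), two pairs being adjacent when their vertices are adjacent and their directions differ. We get a label graph $\Lambda'$ in which $\Lambda_0^+\sqcup\Lambda_1^+$ is embedded. For each $f=(j_0,j_1)$ it has an automorphism $\alpha_f$ with $\alpha_fj_0=j_1$.

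Let $Y^\natural$ be the cover of $Y^\flat$ with vertex spaces $Y^+_\varepsilon\times\{a\}$, for $a\in\mathrm{Aut}(\Lambda')$, in which the edge space indexed by $(f,a)$ joins $Y_0^+\times\{a\}$ to $Y_1^+\times\{a\alpha_f^{-1}\}$. Label $Y_\varepsilon^+\times\{a\}$ by applying $a$ to the original labels. Both ends of the edge space $(f,a)$ then induce the same labelling on $E$, given by $aj_0$.

Thus the disjoint union of all copies of $E$ is $\Lambda'$-labelled. Its vertex set $\Omega$ is the set of edges of direction $d$ in $Y^\natural$. By Fact 2.3(3), $W(\Lambda')$ acts on $\Omega$. A label $e$ moves $\omega\in\Omega$ exactly when $\omega$ lies in a square with a side labelled $e$. (This is the action behind the canonical completion of [HW]; see also [Sh].) Let $\mathcal G$ be the image of $W(\Lambda')$ in $\mathrm{Sym}(\Omega)$.

Let $Y$ be the cover of $Y^\natural$ with vertices $(y,g)$, $g\in\mathcal G$, in which an edge labelled $e$ changes $g$ to $ge$, and edges of direction $d$ preserve $g$. At the vertex $(y,g)$, give the lift of an edge labelled $e$ the new label $(e,geg^{-1})$, and give the lift of $\omega\in\Omega$ the label $\omega g^{-1}$. Define adjacency on $(\Lambda'\times\mathcal G)\sqcup\Omega$ by
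$$(e,t)\sim(e',t')\iff e\sim e',\qquad \omega\sim(e,t)\iff\omega t\ne\omega .$$

The element $geg^{-1}$ does not change when $g$ is multiplied on the right by $e$ or by a label adjacent to $e$. Also $(\omega e)(ge)^{-1}=\omega g^{-1}$. So the labels are well defined and satisfy (l1). Labels at a vertex are distinct. Moreover, $geg^{-1}$ moves $\omega g^{-1}$ if and only if $e$ moves $\omega$, which gives (l2).

The section from Step 2 uses a single $f$, so it lifts to $Y^\natural$. It uses only edges of direction $d$, so it lifts to $Y$. ∎

## 5. Hyperbolization Lemma and the proof of Main Theorem.

For a graph $C$ and an odd number $\ell$, let $C_\ell$ be obtained by subdividing each edge of $C$ into $\ell$ edges. Let $C_\ell\to C$ be the combinatorial map which runs back and forth along each original edge. It is a homotopy equivalence.

**5.1 Lemma (Hyperbolization Lemma).** *Let $d,m\ge1$, and let $\Gamma$ be a label graph whose set of directions is $\{1,\dots,d\}$. Let $C\to T(\Gamma)$ be a combinatorial map of a finite connected graph, sending all edges to edges of direction $d$. Then there are a labelled $d$-folded complex $U$ and an $m$-ample morphism $U\to T(\Gamma)$ such that*

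1. *the components of $U$ have hyperbolic fundamental groups;*
2. *for some odd $\ell$, the composition $C_\ell\to C\to T(\Gamma)$ lifts to $U$.*

The proof occupies Section 6. Here we derive Theorem 1.1 from the lemma.

Put $d=n+1$ and $m=d^2+d$. Since $Q$ is of type $F_{n+1}$, there is a finite connected simplicial complex $B$ with $\pi_1B=Q$ whose universal cover $\tilde B$ is $n$-connected. We call the vertices of $B$ *colours*.

*A folded model for $B$.*

Let $\Xi$ be the complete bipartite graph with $D$ vertices on each side. The product $\Xi^d$ is $d$-folded. For large $D$, its vertices can be coloured so that the following holds.

> (c) Choose one factor of $\Xi^d$, one side of this factor, and a set $R$ of at most $2^m$ vertices in the product of the other factors. Prescribe a colour for each $r\in R$. Then there are more than $2d$ vertices $t$ on the chosen side such that every $(r,t)$ has the colour prescribed for $r$.

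Indeed, for a uniformly random colouring, each of these polynomially many requirements fails with probability exponentially small in $D$.

Let $Z\subset\Xi^d$ be the union of the cubes whose colours span a simplex of $B$. A *palette* is a family $A=(A_v)$ of nonempty subsets of one simplex of $B$, indexed by the positions $v\in\{0,1\}^d$. Let $Z_A$ be the union of the cubes of $\Xi^d$ in which each vertex of position $v$ has its colour in $A_v$. Then $Z_A\subset Z$.

**5.2 Claim.** *Let $z$ be a vertex of $Z_A$, and let $\rho$ be a simplex of $\mathrm{Lk}(z,Z_A)$ with $j\ge0$ vertices. Then the link of $\rho$ in $\mathrm{Lk}(z,Z_A)$ is $(d-j-1)$-spherical.*

**Proof:** For $j=d$ the link is empty, as required. For $j<d$, by Lemma 3.2 it suffices to show that it is $d^2$-conical with respect to the directions missing from $\rho$.

Let $S$ be a $d^2$-configuration for $i$. The cubes of $Z_A$ at $z$ spanned by subsets of $\rho\cup S$ have at most $2^m$ vertices in total, all with the same $i$-th coordinate. By (c), this coordinate can be moved to the opposite side so that all the resulting vertices have colours allowed by $A$. The corresponding edge at $z$ is the required vertex of the link. ∎

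Fix a vertex $r$ of $\Xi^{d-1}$. For each colour $b$ and each $\varepsilon\in\{0,1\}$, choose a vertex $z(b,\varepsilon)=(r,t)$ of colour $b$, with $t$ on side $\varepsilon$. Let $C\subset Z$ be the graph spanned by these vertices. All its edges have direction $d$. Collapsing the edges $[z(b,0),z(b,1)]$ turns $C$ into the 1-skeleton of $B$ with all edges doubled. So $C$ is connected, and the colouring induces an epimorphism $\pi_1C\to Q$.

*The complex $Y$ and the groups $G$ and $N$.*

Let $Y^*\to Z$ be given by Proposition 4.1, with label graph $\Gamma$. All directions occur in $\Gamma$, by (r1), (r2) and Claim 5.2. By (r2), $C$ lifts to $Y^*$, and hence maps to $T(\Gamma)$. Let $U$ and $\ell$ be given by Lemma 5.1. As in other hyperbolization procedures (compare [CD]), we form a fibre product. Let $Y$ be the component of
$$Y^*\times_{T(\Gamma)}U$$
which contains the lift of $C_\ell$.

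Since $Y^*\to T(\Gamma)$ is a local isometry, so is $Y\to U$. Hence $Y$ is labelled, and thus special. Its universal cover is convex in a hyperbolic cube complex, so $G=\pi_1Y$ is hyperbolic.

Let $\pi:Y\to Z$ be the natural morphism. The colouring extends, multi-affinely on cubes, to a map $\varphi:Y\to B$. Because of $C_\ell$, the induced homomorphism $G\to Q$ is onto. Let $N$ be its kernel.

By (r1) and Fact 3.4,
$$\pi^{-1}(c)\to c\ \text{ is $m$-ample for every cube $c$ of $Z$.}\tag{5.1}$$
Put $Y_A=\pi^{-1}(Z_A)$. For the constant palette equal to a simplex $\sigma$, this is $Y_\sigma=\varphi^{-1}(\sigma)$.

**5.3 Claim.** *All vertex links of $Y_A$ are $(n-1)$-connected.*

**Proof:** We use Theorem 9.1 of [Q2], in the following form. Let $K'\to K$ be a simplicial map, injective on simplices, with $K$ $k$-spherical. Suppose that every closed $h$-simplex of $K$ has $(k-h-1)$-spherical link and $h$-spherical preimage. Then $K'$ is $k$-spherical.

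Apply this to $\mathrm{Lk}(y,Y_A)\to\mathrm{Lk}(\pi(y),Z_A)$, with $k=d-1=n$. The assumptions on the target hold by Claim 5.2. The preimage of an $h$-simplex is $\mathrm{Lk}(y,\pi^{-1}(c))$ for an $(h+1)$-cube $c$. This complex is flag, so by (5.1) it is $m$-conical with respect to the directions of $c$. By Lemma 3.2 it is $h$-spherical. ∎

*A filtration by colours.*

**5.4 Claim.** *For nonempty simplices $\tau\subset\sigma$ of $B$, the inclusion $Y_\tau\to Y_\sigma$ is $n$-connected.*

**Proof:** Pass from the constant palette $\tau$ to the constant palette $\sigma$ by adding one colour at one position at a time. Let $A\subset A'$ be consecutive palettes. The vertices of $Y_{A'}$ outside $Y_A$ all have the same position, so no two of them lie in a common cube. The cubes of $Y_{A'}$ containing none of them form $Y_A$.

Add these vertices one by one. Adding $y$ attaches a cone over $\mathrm{Lk}(y,Y_{A'})$ along its base. By Claim 5.3, up to homotopy this attaches only cells of dimension $\ge n+1$. ∎

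**Proof of Theorem 1.1:** Let $\hat Y$ be the pullback of $\tilde B$ along $\varphi$. It is a classifying space for $N$. For a simplex $\sigma$ of $\tilde B$, its preimage $\hat Y_\sigma$ is a copy of the corresponding finite subcomplex of $Y$. For each cube of $\hat Y$, the simplices $\sigma$ such that $\hat Y_\sigma$ contains this cube form a poset with a least element. Hence
$$\hat Y\simeq\operatorname{hocolim}_\sigma\hat Y_\sigma ,$$
where $\sigma$ runs through the face poset of $\tilde B$.

Let $P$ be a functorial Postnikov section, killing the homotopy groups in degrees $\ge n$. Homotopy colimits preserve $n$-connected maps, so the map
$$\operatorname{hocolim}\hat Y_\sigma\to\operatorname{hocolim}P\hat Y_\sigma$$
is $n$-connected. By Claim 5.4, all maps in the diagram $\sigma\mapsto P\hat Y_\sigma$ are weak equivalences. For such a diagram, each of its spaces is the homotopy fibre of the projection from the homotopy colimit to the nerve of the poset (the lemma used to prove Theorem B in [Q1]). Here the nerve is the $n$-connected space $\tilde B$.

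Fix a vertex $o$ of $\tilde B$. It follows that $P\hat Y_o\to\operatorname{hocolim}P\hat Y_\sigma$ induces bijections on $\pi_i$ for all $i\le n-1$. The same is therefore true for the inclusion $\hat Y_o\to\hat Y$. So $\hat Y_o$ is a finite connected complex with fundamental group $N$ and with $\pi_i=0$ for $2\le i\le n-1$. Attaching cells of dimension $\ge n+1$ makes it aspherical. Thus $N$ is of type $F_n$.

By Claim 5.3 and its proof, $\hat Y_o$ has dimension $d$. By (c) and (5.1), each of its $(d-1)$-cubes lies in more than $2d$ of its $d$-cubes. A $d$-cube has only $2d$ facets, so $\hat Y_o$ has more $d$-cubes than $(d-1)$-cubes, and it carries a nonzero $d$-cycle. If $Q$ is infinite, the $d$-dimensional complex $\hat Y$ contains infinitely many disjoint copies of $\hat Y_o$. Then $H_{n+1}(N;\mathbb Z)$ is not finitely generated, and $N$ is not of type $FP_{n+1}$. ∎

**Proof of Corollary 1.2:** For part 1 take $Q=\mathbb Z$.

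For part 2 take a group $Q$ with a finite aspherical presentation and unsolvable word problem [CM]. Membership in $N$ is then undecidable. Fix $1\ne x\in N$. The centralizer of $x$ in $G$ is cyclic and $Q$ is torsion-free, so this centralizer lies in $N$. Hence $gxg^{-1}$ is conjugate to $x$ in $N$ if and only if $g\in N$. A word for $gxg^{-1}$ in the generators of $N$ can be computed from a word for $g$. So the conjugacy problem in $N$ is unsolvable.

For part 3 take Higman's group. It is infinite and acyclic, has a finite classifying space, and has no nontrivial finite quotients (see [DV]). We recall the argument from [BG]. The group $N$ maps onto each finite quotient of $G$. Let $N_0$ be a characteristic subgroup of finite index in $N$. The outer action of $Q$ on $N/N_0$ is trivial, and central extensions of $Q$ split. So $G/N_0\cong(N/N_0)\times Q$, and the map $N\to N/N_0$ extends to $G$. These two facts give surjectivity and injectivity on profinite completions.

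For part 4 we may assume that the prescribed group $Q$ is infinite, replacing it by $Q\times\mathbb Z$ if necessary. Then $N$ is not cyclic, so its centralizer in $G$ is trivial, and $Q\to\mathrm{Out}(N)$ is injective. ∎

## 6. The proof of Hyperbolization Lemma.

We build $U$ one direction at a time. At each stage, copies of a finite cover of the previous complex are joined along randomly chosen locally convex subcomplexes. These must be numerous enough to give ampleness, and sparse enough to create no large grids. We reconcile the two demands with the Lovász Local Lemma, which was used in a related spirit by Osajda [Os]. The estimates work because all sizes remain polynomial in a single parameter $q$.

*The inductive statement.*

Put $M=d(m+1)$ and $a=M+2$. Let $q$ be a power of 2, always assumed sufficiently large. A *constant* is a number independent of $q$. A quantity is *polynomial* if it is bounded by a constant power of $q$.

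For $k=0,\dots,d$ we construct a nonempty $k$-folded $\Lambda_k$-labelled complex $U_k$ and a homomorphism $t:\Lambda_k\to\Gamma$. We call $t(e)$ the *type* of $e$. We require the following.

- (u1) The numbers of vertices of $U_k$ and of $\Lambda_k$ are polynomial.
- (u2) There are an extension $F$ of $\mathbb F_q$ of constant degree and a matrix $b:\Lambda_k\times\Lambda_k\to F$, of rank bounded by a constant, such that $b(e,e')=0$ if and only if $e=e'$ or $e\sim e'$.
- (u3) Let $y$ be a vertex, let $x\in\Gamma$ have direction $\le k$, and let $S$ be a set of at most $m$ labels of edges at $y$, all with types adjacent to $x$. Then at least $q^{(d-k)(m+1)}$ edges at $y$ have labels of type $x$ lying in $S^\perp$.
- (u4) There is a constant $s\ge1$ with the following property. Every reduced path $\alpha$ of length $s$ has at least $a$ distinct labels, and at most $s$ reduced paths (including the trivial one) start at the initial vertex of $\alpha$ and have labels in $\alpha^\perp$.

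For $k=0$ take a point, with no labels. Suppose that $U=U_k$ and $\Lambda=\Lambda_k$ are given, with $k<d$.

**Step 1.** *Patterns.*

Enlarging $F$, choose distinct elements $z_e\in F$ for $e\in\Lambda$. By (u2) we can write $b(e,e')=v_e(w_{e'})$. Here the $w_e$ are nonzero vectors in an $F$-space $V_0$ of constant dimension, and the $v_e$ are linear functionals.

Let $R$ be the free associative $F$-algebra on $X_1,\dots,X_s$, divided by all monomials of degree $>s$. Put
$$\tau_e=\sum_{i=1}^s z_e^{\,i-1}X_i,\qquad \mathcal C=R\otimes V_0,\qquad \Delta=q^M|\mathcal C| .$$
Any $s$ of the elements $\tau_e$ are linearly independent, by Vandermonde's determinant.

Choose a constant $\kappa\ge1$ such that $q^\kappa$ bounds the number of vertices of $U$, as well as $|\Lambda|+1$ and $2|\Gamma|\Delta$. Then choose an even constant $\nu$ with
$$\nu\ge a,\qquad \nu>\kappa(4m+4).$$
It is essential that $\mathcal C$, and hence $\kappa$, is fixed before $\nu$.

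Put $u(e)=(1,z_e,\dots,z_e^{\nu-1})\in F^\nu$. A *pattern* is a pair $P=(x,\lambda)$, where $x\in\Gamma$ has direction $k+1$ and $\lambda:F^\nu\to\mathbb F_q$ is $\mathbb F_q$-linear. Define
$$b(e,P)=\begin{cases}\lambda(u(e))&\text{if }t(e)\sim x,\\ 1&\text{otherwise,}\end{cases}\qquad A_P=\{e\in\Lambda: b(e,P)=0\}.$$
Any $\nu$ of the vectors $u(e)$ are linearly independent. Hence, for fixed $x$ and uniformly random $\lambda$,
$$\text{the events } e\in A_P\text{, for } t(e)\sim x\text{, have probability }1/q\text{ and are $\nu$-wise independent.}\tag{6.1}$$

The matrix $(b(e,P))$ has rank at most $|\Gamma|(\nu[F:\mathbb F_q]+1)$. So we can extend the functionals $v_e$ to a space $V=V_0\oplus V_1$ of constant dimension, and choose vectors $w_P\in V_1$ with $v_e(w_P)=b(e,P)$.

**Step 2.** *A cover of polynomial size.*

We combine the reflection representation of a Coxeter group with a truncated Magnus expansion. For $e\in\Lambda$, define an operator on $R\otimes V$ by
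$$T_e(r\otimes\xi)=\tau_er\otimes v_e(\xi)\,w_e .$$
If $e=e'$ or $e\sim e'$, then $T_eT_{e'}=0$. Since the characteristic is 2, the formula $\psi(e)=1+T_e$ defines a representation $\psi$ of $W(\Lambda)$. Its image $\mathcal G$ has polynomial order.

Put $\xi_P=1\otimes w_P$. Each $T_e$ takes values in $\mathcal C$, so $g\xi_P-\xi_P\in\mathcal C$ for all $g\in\mathcal G$.

**6.1 Claim.** *Let $w=e_1\cdots e_l$ be a reduced word with $l\le s$. Then $\psi(w)$ fixes $\xi_P$ if and only if all letters of $w$ lie in $A_P$.*

**Proof:** We have
$$\psi(w)\xi_P-\xi_P=\sum_{i_1<\dots<i_j} b(e_{i_1},e_{i_2})\cdots b(e_{i_{j-1}},e_{i_j})\,b(e_{i_j},P)\ \tau_{e_{i_1}}\cdots\tau_{e_{i_j}}\otimes w_{e_{i_1}},$$
where the sum is over nonempty subsequences. Call a subsequence a *chain* if its consecutive letters are neither equal nor adjacent, and its last letter is not in $A_P$. The nonzero terms correspond exactly to chains. If all letters lie in $A_P$, there are no chains.

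Otherwise, let $(i_p)$ be a longest chain. Distinct monomials of degree $\le s$ in the elements $\tau_e$, for $e$ occurring in $w$, are linearly independent. So it suffices to show that no other subsequence $(i'_p)$ spells the same word.

Suppose that one does, and that, say, $i_p<i'_p$. These two places carry the same letter. Since $w$ is reduced, some place $h$ between them carries a letter neither equal nor adjacent to it. Then $i_1,\dots,i_p,h,i'_p,\dots,i'_j$ is a longer chain, a contradiction. ∎

Let $\hat U$ be the cover of $U$ with vertices $(y,g)$, $g\in\mathcal G$, in which an edge labelled $e$ changes $g$ to $g\psi(e)$. It is $\Lambda$-labelled, has polynomial size, and inherits (u3) and (u4).

For a pattern $P$ and $\gamma\in\mathcal C$, let $E(P,\gamma)\subset\hat U$ consist of the vertices $(y,g)$ with $g\xi_P-\xi_P=\gamma$, together with all cubes at these vertices whose labels lie in $A_P$. By Claim 6.1, all vertices of these cubes satisfy the same equation, and
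$$\text{a reduced path of length $\le s$ with both ends in $E(P,\gamma)$ has all its labels in $A_P$.}\tag{6.2}$$

**Step 3.** *The random complex.*

Let $L\ge a$ be a constant, to be fixed in Step 4. Erdős and Sachs [ES] showed that for $D\ge3$ there are $D$-regular graphs of girth $>L$ with $D^{O(L)}$ vertices. Pass to a bipartite double cover and split it into perfect matchings. In this way we get a bipartite graph $\Theta_1$ of polynomial size and girth $>L$, whose edges have types $t(f)\in\Gamma$ of direction $k+1$, with exactly $\Delta$ edges of each such type at each vertex.

If $k+1<d$, put $\Theta=\Theta_1$. If $k+1=d$, choose an odd constant $\ell>L$. The map $C_\ell\to T(\Gamma)$ gives $C_\ell$ a bipartition and assigns types to its edges. In this case let $\Theta$ be obtained by attaching a copy of $\Theta_1$ at each vertex of $C_\ell$, respecting the bipartitions. We call the edges of $C_\ell$ *planted*, and all other edges *ordinary*. In both cases $\Theta$ has polynomial size, girth $>L$, and degrees at most $q^\kappa$.

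Independently for each edge $f$ of $\Theta$, choose a uniformly random functional $\lambda_f$, and put $P_f=(t(f),\lambda_f)$. For ordinary $f$, choose also an independent uniformly random $\gamma_f\in\mathcal C$. For planted $f$ put $\gamma_f=0$. Write $A_f=A_{P_f}$ and $E_f=E(P_f,\gamma_f)$, and define
$$U_{k+1}=\big(\hat U\times\Theta^{(0)}\big)\cup\bigcup_f\,(E_f\times f)\ \subset\ \hat U\times\Theta .$$

Let $\Lambda_{k+1}$ consist of the *old* labels $\Lambda$ and of *new* labels, which are the edges of $\Theta$. A new label $f$ is adjacent exactly to the elements of $A_f$. Then $t$ is a homomorphism on $\Lambda_{k+1}$. The link of $(\hat y,\theta)$ is obtained from the link of $\hat y$ by coning off the full subcomplex with labels in $A_f$, for each $f$ at $\theta$ with $\hat y\in E_f$. So $U_{k+1}$ is a $(k+1)$-folded $\Lambda_{k+1}$-labelled complex.

Condition (u1) is clear. For (u2), enlarge $F$ and choose distinct elements $z_f\in F$. Put $b(e,f)=b(f,e)=b(e,P_f)$ and $b(f,f')=z_f-z_{f'}$. This matrix has the required zeros, and its four blocks have bounded rank.

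Put $p_f=1/|\mathcal C|$ for ordinary $f$, and $p_f=1$ for planted $f$. Given $\lambda_f$, a fixed vertex of $\hat U$ lies in $E_f$ with probability at most $p_f$, with equality when $f$ is ordinary. For every vertex $\theta$ of $\Theta$,
$$\sum_{f\ni\theta}p_f\le|\Gamma|q^M+O(1)\le q^{M+1}.\tag{6.3}$$

**Step 4.** *Bad events.*

We list four families of events. Each event depends on the choices made for at most $q^\kappa$ edges of $\Theta$. For each family we check that the sum of the probabilities of its events involving a given edge $f$ is $o(q^{-\kappa})$. We call this sum the *weight* of the family.

**(B1)** Fix vertices $\hat y\in\hat U$ and $\theta\in\Theta$, a type $x$ of direction $k+1$, and a set $S$ of at most $m$ old labels with types adjacent to $x$. The bad event is that fewer than $q^{M-m}/2$ ordinary edges $f$ of type $x$ at $\theta$ satisfy $\hat y\in E_f$ and $S\subset A_f$.

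The number of such edges is binomial, with mean $q^{M-|S|}\ge q^{M-m}\ge q$. By Chernoff's bound, the event has probability at most $\exp(-q/8)$. There are polynomially many such events, so the weight is $o(q^{-\kappa})$.

**(B2)** Fix $y,x,S$ as in (u3) for $U$, and let $\mathcal D$ be the set of labels counted there. Fix distinct edges $f_1,\dots,f_j$ at one vertex of $\Theta$, with $1\le j\le m$ and with types adjacent to $x$. The bad event is
$$|\mathcal D\cap A_{f_1}\cap\dots\cap A_{f_j}|<\mu/2,\qquad\text{where }\mu=|\mathcal D|q^{-j}\ge q.$$

By (6.1), the left side is a sum of $\nu$-wise independent indicators, with mean $\mu$. Its $\nu$-th central moment equals that of a binomial variable, which is $O(\mu^{\nu/2})$. So the event has probability $O(q^{-\nu/2})$. Since $y$ ranges over $U$ and not over $\hat U$, a given edge is involved in $O(q^{\kappa(2m+1)})$ such events. The weight is $o(q^{-\kappa})$ by the choice of $\nu$.

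**(B3)** Fix an embedded path $f_1,\dots,f_L$ in $\Theta$ and a set $S$ of $\nu$ old labels. The bad event is that $S\subset A_{f_i}$ for all $i$.

Its probability is at most $q^{-\nu L}$. The weight is therefore $O(q^{\kappa\nu+\kappa L-\nu L})$. Since $\nu>\kappa$, this is $o(q^{-\kappa})$ for large $L$.

**(B4)** Fix a reduced path $\alpha$ of length $s$ in $\hat U$. Let $\Pi(\alpha)$ be the set of endpoints of the paths in $\hat U$ which start where $\alpha$ does and have labels in $\alpha^\perp$. By Fact 2.3(1) and (u4), $|\Pi(\alpha)|\le s$. Call $f$ *$\alpha$-active* if $A_f$ contains all labels of $\alpha$ and $E_f$ meets $\Pi(\alpha)$. Fix also a subtree of $\Theta$ with $L$ edges. The bad event is that all its edges are $\alpha$-active.

Since $\alpha$ has at least $a$ labels and $a\le\nu$, an edge $f$ is $\alpha$-active with probability at most $s\,p_f\,q^{-a}$. By (6.3), these probabilities add up to at most $s/q$ at each vertex of $\Theta$. Every subtree containing $f$ can be grown from $f$ one edge at a time, each new edge being attached at one of at most $L$ vertices. So for fixed $\alpha$, the events involving $f$ have total probability at most $(Ls/q)^{L-1}$. The number of paths $\alpha$ is polynomial, with exponent independent of $L$. Hence the weight is $o(q^{-\kappa})$ for large $L$.

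Fix $L$ large enough for (B3) and (B4). For large $q$ and for each bad event, the bad events sharing an edge of $\Theta$ with it, itself included, have total probability at most $1/4$. Apply the general Local Lemma (Lemma 5.1.1 in [AS]), assigning to each event twice its probability. It shows that with positive probability no bad event occurs. We fix such an outcome.

Condition (u3) for $U_{k+1}$ now follows. For $x$ of direction $k+1$, the set $S$ consists of old labels. We use (B1) and the inequality $q^{M-m}/2\ge q^{(d-1)(m+1)}$. For $x$ of direction $\le k$, we use (u3) for $U$ if $S$ contains no new label. Otherwise we use (B2) and the inequality $\mu/2\ge q^{(d-k-1)(m+1)}$.

**Step 5.** *Verification of* (u4).

Call a reduced path in $U_{k+1}$ *dense* if it does not contain $s$ consecutive edges with old labels.

**6.2 Claim.** *A dense path of length at least $sL$ has at least $L$ edges with new labels, and the first $L$ of these labels form an embedded path in $\Theta$.*

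**Proof:** The first assertion is clear. Suppose that two consecutive new labels are both equal to $f$. The subpath between them is reduced, has length $<s$, and projects to a path in $\hat U$ with both ends in $E_f$. By (6.2), all its labels are adjacent to $f$. This is impossible in a reduced word. So the new labels form a path without backtracking in $\Theta$, and $\Theta$ has girth $>L$. ∎

**6.3 Claim.** *Let $\alpha$ be a reduced path of length $s$ in $U_{k+1}$ with only old labels. Then every reduced path $\beta$ with the same initial vertex and with labels in $\alpha^\perp$ has length $<sL$. There are at most $s_1=(s^2+L+1)^{sL}$ such paths.*

**Proof:** First, $\beta$ is dense. Otherwise, use Fact 2.3(2) to move $\alpha$ to the start of a subpath of $\beta$ with $s$ old labels. After projection to $\hat U$, the $s+1$ initial segments of this subpath contradict (u4).

Let $(\hat y,\theta)$ be the initial vertex, and view $\alpha$ as a path in $\hat U$. The projection of $\beta$ to $\hat U$ starts at $\hat y$ and has labels in $\alpha^\perp$. So its vertices lie in $\Pi(\alpha)$, and every new label of $\beta$ is $\alpha$-active. By (B4) and the girth condition, the component of $\theta$ in the graph of $\alpha$-active edges has fewer than $L$ edges. All new labels of $\beta$ lie in this component. By Claim 6.2, $\beta$ has length $<sL$.

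Now let $we$ be the word of an initial segment of the projection of $\beta$. The letter $e$ occurs an odd number of times in one of the words $w$, $we$, and hence it occurs in a reduced form of that word. By Fact 2.3(1), $e$ is a label of one of the at most $s$ reduced paths counted in (u4), each of which has length $<s$. So at most $s^2$ old labels and fewer than $L$ new labels are available for $\beta$. This gives the stated bound. ∎

Put $s'=\max\{sL,\ s_1,\ (\nu+1)^s\}$, and let $\alpha$ be a reduced path of length $s'$ in $U_{k+1}$.

Suppose that $\alpha$ is not dense. Then it has a subpath $\alpha_0$ of length $s$ with old labels, at least $a$ of which are distinct. By Fact 2.3(2), each path with labels in $\alpha^\perp$ from the initial vertex of $\alpha$ can be moved to the initial vertex of $\alpha_0$. By Claim 6.3, at most $s_1$ of these paths are reduced.

Suppose that $\alpha$ is dense. By Claim 6.2, it has $L\ge a$ distinct new labels forming an embedded path in $\Theta$. So $\alpha^\perp$ consists of old labels, and by (B3) there are fewer than $\nu$ of them. A reduced path with labels in $\alpha^\perp$, starting where $\alpha$ does, has length $<s$. Otherwise Claim 6.3, applied to its first $s$ edges, would show that $\alpha$ has length $<sL$. So there are at most $(\nu+1)^s$ such paths.

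Thus (u4) holds for $U_{k+1}$ with the constant $s'$, and the induction is complete.

*Conclusion of the proof.*

Fix $q$ large enough for all $d$ stages, and put $U=U_d$. The homomorphism $t$ induces a morphism $U\to T(\Gamma)$, which is $m$-ample by (u3). By (u4) and Fact 2.3(4), the components of $U$ have hyperbolic fundamental groups.

The image of $C$ in $T(\Gamma)$ lies over a single edge $\{v\}\times I$ of $I^d$. By (u3) with $S=\emptyset$, each vertex of $U_{d-1}$ has edges of all directions $<d$. So some vertex $y$ of $U_{d-1}$ has position $v$. For every planted edge $f$ we have $\gamma_f=0$, and hence $(y,1)\in E_f$. Therefore $\{(y,1)\}\times C_\ell$ is contained in $U$, and it is the required lift. This proves Lemma 5.1. ∎
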